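\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\ind}[1]{\mathbb{I}(#1)}
\def\pr{\mathrm{Pr}}
\def\E{\mathrm{E}}
\def\KL{\mathrm{KL}}
\def\cA{\mathcal{A}}
\def\cP{\mathcal{P}}
\def\cX{\mathcal{X}}
\def\eps{\varepsilon}

\begin{document}
\title{\textbf{A model-free equivalence between changepoint detection and two-sample testing}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Minimax theory for changepoint testing has been developed one model at a time, and an iterated logarithm of the sample size $n$ keeps appearing in it. We prove one theorem that covers every model with independent observations. Up to a factor $1+o(1)$ in the sample sizes, a change at an unknown location is detectable if and only if there are consistent two-sample tests, one for each length $k$ of the shorter segment, whose sizes $a_k$ satisfy $\sum_k a_k/k\to0$ uniformly over the null hypothesis. Nothing is assumed about the sample space, the dimension, the tails or the nuisance parameters, and both directions are efficient reductions. Necessity follows from an inequality on the symmetric group. For Gaussian means with any known covariance and any structure of the change, the detection boundary, including its constant, is that of a single Gaussian vector tested at level $1/\log n$. We also obtain the minimax rates for changes in large-alphabet distributions and in smooth densities, and extend the equivalence to nonparametric classes of mixing time series.
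\end{abstract}

\section{Introduction}\label{sec:intro}

The first step in analysing a long data sequence is often to decide whether its distribution stays the same throughout. Suppose that $X_1,\ldots,X_n$ are independent elements of a measurable space $\cX$, with laws in a model $\cP$. A changepoint splits them into two segments, the shorter of which has length $k\le K:=\lfloor n/2\rfloor$. Let $\cA_k\subset\cP\times\cP$ contain the changes that one wishes to detect at this length, and let $\lambda_n\in\{1,\ldots,K\}$ be a trimming parameter. We study the problem
\begin{align}\label{H0}
\begin{gathered}
H_0:\ X_1,\ldots,X_n\ \text{have a common law}\ P\in\cP\quad\text{versus}\\
H_1:\ \text{for some}\ \lambda_n\le k\le K\ \text{and}\ (P,Q)\in\cA_k,\ \text{the first $k$ or the last $k$}\\
\text{observations have law $P$, and the others have law $Q$.}
\end{gathered}
\end{align}
All of $\cX$, $\cP$ and $\cA_k$ may depend on $n$. The size of a test and its type II error are understood as suprema over $H_0$ and $H_1$. The minimax risk $R_n$ is the infimum of their sum over all tests.

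The most studied case is a change in a $p$-dimensional mean, where tests aggregate cumulative sum (CUSUM) statistics over coordinates and locations. Maxima suit sparse changes (Jirak, 2015), and sums of squares suit dense ones. Wang and Feng (2022) proved that these two types of statistic are asymptotically independent, and combined them into an adaptive test that runs in $O(np)$ time. They named covariance matrices, regression coefficients and temporal dependence as the next targets. Recent procedures include those of Zhao and Feng (2026) and Yan et al.\ (2026). Two questions underlie this line of work. Which changes can be detected at all when the location is unknown? Does a fast test lose anything?

So far the answers have been specific to the model. For a univariate Gaussian mean the squared signal must be of order $\log\log n$ (Arias-Castro et al., 2011; Verzelen et al., 2023). Following Enikeeva and Harchaoui (2019), Liu et al.\ (2021) found the rate for an $s$-sparse change with identity covariance. With $L=\log\log(8n)$, it is
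\begin{align}\label{LGS}
\sqrt{pL}\quad\text{if}\ s\ge\sqrt{pL},\qquad\quad \max\{s\log(epL/s^2),L\}\quad\text{otherwise}.
\end{align}
Li et al.\ (2023) treated heavy tails, and Moen (2024) variances and covariances. The upper bounds in such work apply two-sample tests along a geometric grid of locations; see Pilliat et al.\ (2023) for a general aggregation scheme. The lower bounds rest on likelihood calculations across all scales in the model at hand. For sequential problems, Ramdas (2026) characterized when detection is possible at all. We know of no result that locates the detection boundary of \eqref{H0} in a general model.

This paper gives such a result. The main idea is that every changepoint test can be converted into two-sample tests whose level is, on average over the scales, smaller by a factor $\log n$. The contributions are as follows.
\begin{itemize}
\item[(a)] We give finite-sample reductions in both directions between \eqref{H0} and two-sample testing, each of which changes the sample sizes by a factor arbitrarily close to one (Theorem \ref{thm:main}). They yield an integral test for detectability in any dominated model (Theorem \ref{thm:integral}). In particular, whenever consistent detection is possible, a Bonferroni combination of $O(\log n)$ two-sample tests is optimal to first order in the sample size.
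\item[(b)] In invariant models, which include mean, covariance and regression models, the criterion becomes two-sample testing at level $1/\log(n/\lambda_n)$ (Theorem \ref{thm:level}). For Gaussian means the whole risk curve is determined in this way, for every known covariance and every structure of the change (Theorem \ref{thm:gauss}). We also determine the minimax rates, with no logarithmic gap, for distributions on $p$ categories and for H\"older densities (Theorem \ref{thm:rates}).
\item[(c)] We extend the equivalence to $\beta$-mixing time series whose dependence structure is otherwise unknown (Theorem \ref{thm:dep}).
\end{itemize}

Section \ref{sec:equiv} states the equivalence, Section \ref{sec:bound} derives detection boundaries from it, and Section \ref{sec:dep} treats dependent data. Section \ref{sec:final} discusses the scope of the results. The proofs are in the Supplementary material.

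\textbf{Notations}: A test is a measurable function with values in $[0,1]$. We write $\E_{k,P,Q}$ for expectation when the first $k$ observations have law $P$ and the rest have law $Q$. For a two-sample test, $\E_{P,Q}$ refers to a first sample from $P$ and an independent second sample from $Q$. Under $\E_P$ all observations have law $P$. The symbols $\lesssim$ and $\gtrsim$ hide constant factors, and $\KL$ is the Kullback--Leibler divergence. Sums and maxima over $k$ run from $\lambda_n$ to $K$ unless stated otherwise.

\section{The equivalence}\label{sec:equiv}

\subsection{Two reductions}

We need one convention: a change that is to be detected from a short segment is also to be detected from a longer one.

\begin{assumption}[Nested alternatives]\label{asmp:nest}
$\cA_k\subset\cA_{k+1}$ for $\lambda_n\le k<K$.
\end{assumption}

Define the weights $w_k=1/k$ for $k<K$ and $w_K=1$. Their sum $H=\sum_kw_k$ counts the scales, and
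\[
1+\log(K/\lambda_n)\le H\le2+\log(K/\lambda_n).
\]
For $c>0$, a \emph{$c$-family} is a collection $(\psi_k)$ of two-sample tests, in which $\psi_k$ receives samples of sizes $\lceil ck\rceil$ and $\lceil c(n-k)\rceil$. Thus $c=1$ corresponds to knowing the changepoint. The \emph{type II error} and the \emph{integrated size} of the family are, respectively,
\[
\max_k\sup_{(P,Q)\in\cA_k}\E_{P,Q}(1-\psi_k)\qquad\text{and}\qquad\sup_{P\in\cP}\sum_kw_k\E_P\psi_k .
\]

\begin{theorem}\label{thm:main}
Suppose Assumption \ref{asmp:nest} holds. Let $n\ge2$, $0<\eps\le1/2$ and $0<t<1$.
\begin{itemize}
\item[(i)] A $(1-\eps)$-family with integrated size $\kappa$ and type II error $\beta$ yields a test of \eqref{H0} with size at most $2\kappa/\eps$ and type II error at most $\beta$. This test evaluates at most $2H/\eps$ two-sample tests.
\item[(ii)] A test of \eqref{H0} with size $\alpha$ and type II error $\beta$ yields a $(1+\eps)$-family with type II error at most $(\alpha+\beta)/(1-t)$ and integrated size at most
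\[
\alpha\{12t^{-2}+2+\log(1/\eps)\}.
\]
Here $\psi_k$ uses exactly $k$ observations from the first sample, and between $n-k$ and $(1+\eps)(n-k)$ from the second.
\end{itemize}
\end{theorem}

\begin{remark}
Part (i) is a randomized form of the usual geometric grid, as in Liu et al.\ (2021). The new statement is (ii). Using a changepoint test $\phi$ itself at every $k$ would only bound the integrated size by $\alpha H$, and the point is to remove the factor $H$. Take $m=\lfloor\eps n/2\rfloor$ further observations from the second sample, and put
\begin{align}\label{f}
f(x_1,\ldots,x_{n+m})=\phi(x_1,\ldots,x_n)-\phi(x_{m+1},\ldots,x_{n+m}).
\end{align}
For $k\le m$, let $f_k$ be the average of $f$ over all permutations of its arguments that map $\{1,\ldots,k\}$ to itself, and let
\begin{align}\label{psi}
\psi_k=\ind{f_k>t}.
\end{align}
Under a change at $k$ this averaging preserves the mean of $f$, so $\psi_k$ inherits the power of $\phi$. Under $H_0$, given the pooled sample, $f$ has mean zero and the $f_k$ are its projections onto subspaces that are almost orthogonal at distant scales. This gives $\sum_{k\le m}k^{-1}\E f_k^2\le6\E f^2$ (Lemma \ref{lem:bessel}), whatever the data are.
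\end{remark}

\begin{remark}
Both reductions are computationally cheap. For statistics based on sample means in $\mathbb R^p$, (i) costs $O(np)$ operations plus $O(\log n)$ two-sample evaluations. In (ii) with $t=1/2$, one may replace $f_k$ by an average over $\lceil64\log(eH)\rceil$ random permutations. The bound on the type II error is unchanged, because the mean is. By Hoeffding's inequality the size is at most $\pr(f_k>1/4)+H^{-2}$, so the bound on the integrated size holds with $t=1/4$ and an extra term $1/H$. Hence $O(\log\log n)$ calls to $\phi$ suffice.
\end{remark}

\subsection{An integral test}

The integrated size still links the different values of $k$. Duality separates them. For a finitely supported prior $\mu$ on $\cP$, let $a_k(\mu;c,\beta)$ be the infimum of $\int\E_P\psi\,d\mu(P)$ over two-sample tests $\psi$ that have sample sizes $\lceil ck\rceil,\lceil c(n-k)\rceil$ and power at least $1-\beta$ on $\cA_k$. Define
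\[
I_n(c,\beta)=\sup_\mu\sum_kw_k\,a_k(\mu;c,\beta).
\]

\begin{theorem}\label{thm:integral}
Suppose Assumption \ref{asmp:nest} holds and $\cP$ is dominated by a $\sigma$-finite measure.
\begin{itemize}
\item[(i)] If $I_n(c,\beta)\to0$ for some $c<1$ and all $\beta\in(0,1)$, then $R_n\to0$.
\item[(ii)] If $R_n\to0$, then $I_n(c,\beta)\to0$ for all $c>1$ and all $\beta\in(0,1)$.
\item[(iii)] If $I_n(c,\beta)\to\infty$ for some $c>1$ and $\beta\in(0,1)$, then $\liminf R_n\ge\beta$.
\end{itemize}
\end{theorem}

\begin{remark}
The criterion resembles the Kolmogorov--Erd\H{o}s test for random walks (Erd\H{o}s, 1942), and $H$ plays the role of the logarithmic time horizon in Darling and Erd\H{o}s (1956). Those results describe one statistic, whereas Theorem \ref{thm:integral} constrains all tests. It also covers adaptation, since $\cA_k$ may be a union over sparsity levels or other patterns, each with its own signal strength.
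\end{remark}

\section{Detection boundaries}\label{sec:bound}

\subsection{Invariant models}

Let $\beta_k(c)$ be the minimax type II error over $\cA_k$ among two-sample tests that have sample sizes $\lceil ck\rceil,\lceil c(n-k)\rceil$ and size at most $1/H$ for every $P\in\cP$.

\begin{assumption}[Invariance]\label{asmp:inv}
$\cX$ is Euclidean, and $\cP$ is the orbit of a law with a positive Lebesgue density under a closed solvable group $G$ of invertible affine maps. Moreover, $(P,Q)\in\cA_k$ implies $(gP,gQ)\in\cA_k$ for all $g\in G$.
\end{assumption}

\begin{remark}
Translations and positive coordinatewise scalings give the mean-change model with unknown baseline and unknown variances, for a given law of the standardized noise. Lower triangular affine maps give the Gaussian model with unknown mean and covariance, with alternatives defined by the Mahalanobis distance or by the eigenvalues of $\Sigma_Q^{-1}\Sigma_P$. The maps $(z,y)\mapsto(z,\sigma y+b^\top z)$ give linear regression with unknown coefficients and noise level, for given laws of the design and the standardized noise. In the first and third cases the standardized change may range over arbitrary sets, such as sets of sparse vectors.
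\end{remark}

\begin{theorem}\label{thm:level}
Suppose Assumption \ref{asmp:nest} holds and $H\to\infty$.
\begin{itemize}
\item[(i)] If $\max_k\beta_k(c)\to0$ for some $c<1$, then $R_n\to0$.
\item[(ii)] If Assumption \ref{asmp:inv} holds and $R_n\to0$, then $H^{-1}\sum_kw_k\beta_k(c)\to0$ for all $c>1$.
\end{itemize}
\end{theorem}

\begin{remark}
An average appears in (ii) because a test can always favour a few scales. Some condition on the model is also needed, because the pooled data may reveal the relevant scale. For instance, let an observation consist of a nonrandom label $j\in\{0,1,\ldots\}$ and a normal variable with unit variance. Let $\cA_k$ contain the pairs with a common label $j\le\log_2k$ whose means differ by at least $\omega_n2^{-j/2}$, where $\omega_n\to\infty$ and $\omega_n^2=o(\log H)$. Comparing the first and last $2^j$ observations is consistent, yet $\beta_k(c)\to1$ for every $k$. This is why Theorem \ref{thm:integral} uses one prior $\mu$ for all $k$.
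\end{remark}

\subsection{Gaussian means}

Let $\cP=\{N(\nu,\Sigma):\nu\in\mathbb R^p\}$, with $\Sigma$ known and positive definite. Let $\Theta\subset\mathbb R^p$ be any set such that $u\Theta\subset\Theta$ whenever $|u|\ge1$. Examples are the sparse, group-sparse or low-rank elements whose norm, of any kind, is at least one. Let $\cA_k$ contain the pairs whose mean difference $\delta$ satisfies $\{k(n-k)/n\}^{1/2}\delta\in\rho\Theta$, and write $R_n(\rho)$ for the minimax risk.

For a single vector $Y\sim N(\theta,\Sigma)$, let $B(\rho,a)$ be the minimax type II error for testing $\theta=0$ against $\theta\in\rho\Theta$ at level $a$.

\begin{theorem}\label{thm:gauss}
For $0<\eps\le1/2$ there is a constant $C_\eps$, depending only on $\eps$, such that for all $n,p,\lambda_n,\Sigma,\Theta$ and $\rho>0$,
\[
B\{(1+\eps)\rho,1/H\}-C_\eps H^{-\eps/18}\le R_n(\rho)\le B\{(1-\eps)\rho,1/H\}+C_\eps H^{-\eps/18}.
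\]
\end{theorem}

\begin{remark}
When $H\to\infty$, the two problems therefore have the same detection boundary, including its constant. This explains the form of \eqref{LGS}. Let $\Sigma=I_p$, and take the uniform prior on $s$-sparse vectors with nonzero entries $\pm\rho/\sqrt s$. The likelihood ratio of $Y$ has second moment at most $\exp[s^2\{\cosh(\rho^2/s)-1\}/p]$ (Baraud, 2002). By the Cauchy--Schwarz inequality, $B(\rho,1/H)\ge1-H^{-1/4}$ when
\[
\rho^2\le s\,\mathrm{arccosh}\{1+p\log H/(2s^2)\}.
\]
Together with the bound $\rho^2\gtrsim\log H$ from a single alternative, this is the lower bound in \eqref{LGS} for large $n$. No changepoint calculation is involved.
\end{remark}

\subsection{Large alphabets and smooth densities}

Wang et al.\ (2018) studied changes in multinomial data with many categories. Madrid Padilla et al.\ (2019) studied the localization of changes in a density, with bounds that match up to logarithmic factors. Theorem \ref{thm:main} gives the exact order of the detection boundary in both models. In this subsection $\lambda_n=1$, and both $P$ and $Q$ are unknown.

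\begin{theorem}\label{thm:rates}
Let $\eta\in(0,1)$.
\begin{itemize}
\item[(i)] Let $\cP$ contain all laws on $p\ge2$ categories, and let $\cA_k=\{(P,Q):k\|P-Q\|_1^2\ge\rho^2\}$. Put
\[
L=\log\log(16+n^3/p^2),\qquad r=L+\sqrt{pL}+p\sqrt{L/n},
\]
and suppose $r\le n$. There are $c_\eta,C_\eta>0$, depending only on $\eta$, such that $R_n\le\eta$ if $\rho^2\ge C_\eta r$, and $R_n\ge1-\eta$ if $0<\rho^2\le c_\eta r$.
\item[(ii)] Let $\cP$ contain the densities on $[0,1]^d$ whose H\"older norm of order $s>0$ is at most $C_0>1$. Put $L=\log\log(16n)$, and let
\[
\cA_k=\{(P,Q):\|P-Q\|_1\ge\rho r_k\},\qquad r_k=(\sqrt L/k)^{2s/(4s+d)}+\sqrt{L/k}.
\]
There are $c_\eta,C_\eta>0$, depending only on $\eta,s,d,C_0$, such that $R_n\le\eta$ if $\rho\ge C_\eta$, and $R_n\ge1-\eta$ if $0<\rho\le c_\eta$.
\end{itemize}
\end{theorem}

\begin{remark}
In (i) the iterated logarithm is taken of $n^3/p^2$. As $p$ approaches $n^{3/2}$, fewer scales carry detectable changes, and the cost of the unknown location falls to a constant factor.
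\end{remark}

\section{Temporal dependence}\label{sec:dep}

Now let $\cP$ be a class of laws of strictly stationary sequences in a standard Borel space, whose $\beta$-mixing coefficients at lag $g$ are at most $\mathfrak b_n(g)$. Under $H_0$ the data are a stretch of some $P\in\cP$. Under $H_1$ the shorter and longer segments are stretches of $P$ and $Q$, with $(P,Q)\in\cA_k$. They may be coupled in any way that respects the mixing bound, which includes independence. The tests of a $c$-family receive two independent stretches.

For $\vartheta\in(0,1)$, let $P^\vartheta$ be the law of the following stationary sequence. It follows $P$, but after each observation, independently with probability $\vartheta$, it restarts with an independent copy of $P$.

\begin{assumption}[Temporal dependence]\label{asmp:dep}
(i) There are positive integers $g_n=o(\lambda_n)$ with $(n/\lambda_n)H\mathfrak b_n(g_n)\to0$. (ii) For all $\vartheta\in(0,1)$, $P\in\cP$ implies $P^\vartheta\in\cP$, and $(P,Q)\in\cA_k$ implies $(P^\vartheta,Q^\vartheta)\in\cA_k$. (iii) For some fixed $\delta>0$, $\lambda_n\le(1-\delta)K$ and $\cA_k=\cA_K$ for all $k\ge(1-\delta)K$.
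\end{assumption}

\begin{remark}
Part (i) holds if $\mathfrak b_n(g)\lesssim g^{-a}$ and $\lambda_n\ge n^\lambda$ with $\lambda>1/(1+a)$. Part (ii) holds whenever the classes are defined by the mixing bound and by conditions on the law of one observation, such as its tails, mean, covariance or regression coefficients. Indeed, restarts preserve that law. They also preserve the mixing bound: it holds given the restart times, and the conditional laws of the past and the future depend on disjoint sets of restart indicators. A fixed parametric time series model does not in general satisfy (ii). In (iii), $\delta$ may be arbitrarily small.
\end{remark}

\begin{theorem}\label{thm:dep}
Suppose Assumptions \ref{asmp:nest} and \ref{asmp:dep} hold.
\begin{itemize}
\item[(i)] If, for some $c<1$, there are $c$-families whose type II error and integrated size tend to zero, then $R_n\to0$.
\item[(ii)] If $R_n\to0$, then such $c$-families exist for every $c>1$.
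\end{itemize}
\end{theorem}

\section{Concluding remarks}\label{sec:final}

We have shown that the detection boundary for a single changepoint is determined, to first order in the sample size, by two-sample problems. The iterated logarithm in the known rates is $\log H$, where $1/H$ is the level at which those problems have to be solved. Upper bounds, lower bounds and adaptive procedures can thus be carried over from the two-sample literature.

The theory does not solve the two-sample problems themselves, and some of them remain hard. It concerns first-order minimax behaviour, and its error terms vanish slowly in $n$. Limit distributions such as those of Wang and Feng (2022) are therefore still needed for accurate calibration. Estimation of the location and multiple changepoints are not treated here.

\newpage
\setcounter{section}{0}
\setcounter{equation}{0}
\renewcommand{\thesection}{S\arabic{section}}
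\renewcommand{\theequation}{S.\arabic{equation}}
\renewcommand{\thelemma}{S.\arabic{lemma}}
\begin{center}{\Large\textbf{Supplementary material}}\end{center}

The published results used in the proofs are stated in Section \ref{sec:facts}.

\section{Proof of Theorem \ref{thm:main}}

\subsection{An inequality on the symmetric group}

\begin{lemma}\label{lem:bessel}
Let $\pi$ be a uniform permutation of $\{1,\ldots,N\}$, $N\ge2$, and let $S_k=\{\pi(1),\ldots,\pi(k)\}$. If $F=F(\pi)$ has mean zero, then
\[
\sum_{k=1}^{N-1}\frac{N}{k(N-k)}\,\E\big\{\E(F\mid S_k)^2\big\}\le6\,\E F^2 .
\]
\end{lemma}

Step 1 below is a without-replacement analogue of the maximal correlation bound of Dembo et al.\ (2001). It uses the classical commutation relation for up and down operators; compare Stanley (1988). Step 3 is the standard proof of Bessel's inequality for almost orthogonal vectors (Bombieri, 1971).

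\begin{proof}
Put $v_k=N/\{k(N-k)\}$ and $h(x)=\{x/(N-x)\}^{1/2}$.

\textbf{Step 1}: We claim that if $G_k=G_k(S_k)$ and $G_l=G_l(S_l)$ have mean zero and $1\le k\le l<N$, then
\begin{align}\label{maxcor}
|\E G_kG_l|\le\frac{h(k)}{h(l)}\,(\E G_k^2\,\E G_l^2)^{1/2}.
\end{align}
For a function $g$ on $k$-subsets, define $Ug$ on $(k+1)$-subsets and $Dg$ on $(k-1)$-subsets by $Ug(B)=\sum_{A\subset B}g(A)$ and $Dg(B)=\sum_{A\supset B}g(A)$. Let $\|\cdot\|$ be the Euclidean norm for counting measure. The expansions of $\|Ug\|^2$ and $\|Dg\|^2$ have the same off-diagonal terms, and their diagonal coefficients are $N-k$ and $k$. Hence
\[
\|Ug\|^2=\|Dg\|^2+(N-2k)\|g\|^2 .
\]
The operators $U$ and $D$ are adjoint, and both preserve the property of summing to zero. Let $u_k$ be the squared norm of $U$ on zero-sum functions on $k$-subsets, with $u_0=0$. Then $u_k\le u_{k-1}+N-2k$, so $u_k\le k(N-k-1)$.

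Now $\E\{g(S_k)\mid S_{k+1}\}=Ug(S_{k+1})/(k+1)$ and $\binom Nk/\binom N{k+1}=(k+1)/(N-k)$. For zero-sum $g$ it follows that
\[
\E\big[\E\{g(S_k)\mid S_{k+1}\}^2\big]\le\frac{k(N-k-1)}{(k+1)(N-k)}\E g(S_k)^2=\frac{h(k)^2}{h(k+1)^2}\E g(S_k)^2 .
\]
Since $(S_k)$ is a Markov chain, we may iterate this bound up to $l$. The Cauchy--Schwarz inequality then gives \eqref{maxcor}.

\textbf{Step 2}: Let $\varrho_{kl}=h\{\min(k,l)\}/h\{\max(k,l)\}$. The function $2h'(x)=Nx^{-1/2}(N-x)^{-3/2}$ is convex, and $v_lh(l)=2h'(l)$. Therefore
\[
\sum_{l<k}v_l\varrho_{kl}\le\frac1{h(k)}\int_{1/2}^{k-1/2}2h'(x)\,dx\le2 .
\]
The symmetry $l\mapsto N-l$ gives the same bound for $l>k$, and $v_k\le2$. Hence $\sum_{l=1}^{N-1}v_l\varrho_{kl}\le6$.

\textbf{Step 3}: Take $G_k=\E(F\mid S_k)$ and $T=\sum v_k\E G_k^2$, with all sums running from $1$ to $N-1$. By Steps 1 and 2,
\[
\E\Big(\sum v_kG_k\Big)^2\le\sum_{k,l}v_kv_l\varrho_{kl}\,\frac{\E G_k^2+\E G_l^2}2\le6T .
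\]
Thus $T=\E(F\sum v_kG_k)\le(6T\,\E F^2)^{1/2}$, which proves the lemma.
\end{proof}

\subsection{From a changepoint test to two-sample tests}

\begin{lemma}\label{lem:key}
Let $\phi$ be any test on $\cX^n$, and let $1\le m<n$ and $0<t<1$. For $k\le m$, define $\psi_k$ by \eqref{f}--\eqref{psi}, regarding its first $k$ arguments as the first sample. For all probability measures $P$ and $Q$,
\[
\sum_{k=1}^m\frac{\E_P\psi_k}k\le\frac{12}{t^2}\,\E_P\phi,\qquad
\E_{P,Q}(1-\psi_k)\le\frac{\E_Q\phi+\E_{k,P,Q}(1-\phi)}{1-t}.
\]
\end{lemma}

\begin{proof}
Let $N=n+m$ and fix $x\in\cX^N$. Write $x_\pi=(x_{\pi(1)},\ldots,x_{\pi(N)})$ and $F(\pi)=f(x_\pi)$. The two terms in \eqref{f} have the same average over $\pi$, so $F$ has mean zero. Also $\E(F\mid S_k)=f_k(x_\pi)$. Since $|f|\le1$, $f^2$ is at most the sum of the two terms in \eqref{f}. Lemma \ref{lem:bessel} gives
\[
\sum_{k=1}^mk^{-1}\E_\pi f_k(x_\pi)^2\le6\E_\pi f(x_\pi)^2\le12\E_\pi\phi(x_{\pi(1)},\ldots,x_{\pi(n)}).
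\]
Integrate with respect to $P^{\otimes N}$, which is permutation invariant, and use $\psi_k\le f_k^2/t^2$. This proves the first bound.

The law $P^{\otimes k}\otimes Q^{\otimes(N-k)}$ is invariant under the permutations that define $f_k$. As $k\le m$, the last $n$ observations all have law $Q$. Hence $\E_{P,Q}f_k=\E_{k,P,Q}\phi-\E_Q\phi$. The second bound is Markov's inequality for $1-f_k\ge0$.
\end{proof}

To prove Theorem \ref{thm:main}(ii), let $m=\lfloor\eps n/2\rfloor$, so that $m<K$ and $m\le\eps(n-k)$. Use Lemma \ref{lem:key} for $k\le m$. For $k>m$, apply $\phi$ itself to $k$ observations from the first sample followed by $n-k$ from the second. Each of these latter tests has size at most $\alpha$ and type II error at most $\beta$. Their total weight is at most $2+\log\{K/(m+1)\}\le2+\log(1/\eps)$. \qed

\subsection{From two-sample tests to a changepoint test}\label{sec:grid}

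Let $q=1/(1-\eps)$, and let $V$ be uniform on $[0,1)$. Define the grid
\[
\mathcal G=\big\{\min(\lfloor\lambda_nq^{j+V}\rfloor,K):j=0,1,\ldots\big\}.
\]
Since $\log q\ge\eps$, it has at most $2+(H-1)/\eps\le H/\eps$ points. For $l<K$ we have $\pr(l\in\mathcal G)\le\log(1+1/l)/\log q$. So $\pr(l\in\mathcal G)\le w_l/\eps$ for all $l$.

For each $l\in\mathcal G$, apply $\psi_l$ to the first $\lceil(1-\eps)l\rceil$ and the last $\lceil(1-\eps)(n-l)\rceil$ observations, which are disjoint. Apply it again with the two ends of the sequence exchanged. Our test is the maximum of all these values. Its size is at most $2\kappa/\eps$.

Suppose that the shorter segment has length $k$. The grid always contains some $l$ with $k\le l<qk$. Then $\lceil(1-\eps)l\rceil\le k$ and $\lceil(1-\eps)(n-l)\rceil\le n-k$. One of the two applications of $\psi_l$ therefore receives a sample from $P$ and a sample from $Q$. Since $\cA_k\subset\cA_l$, its power is at least $1-\beta$. This proves Theorem \ref{thm:main}(i). \qed

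\section{Proof of Theorem \ref{thm:integral}}

By domination, the $c$-families with type II error at most $\beta$ form a nonempty, convex and weak$^*$ compact subset of a finite product of $L^\infty$ spaces. The quantity $\sum_kw_k\int\E_P\psi_k\,d\mu(P)$ is affine in $\mu$, and it is affine and weak$^*$ continuous in $(\psi_k)$. For fixed $\mu$ it can be minimized over each $\psi_k$ separately. By Lemma \ref{lem:facts}(a), the smallest integrated size of such a family is $I_n(c,\beta)$.

Theorem \ref{thm:main}(i) now gives
\[
R_n\le\beta+2I_n(1-\eps,\beta)/\eps .
\]
If $R_n<R<\beta$, apply Theorem \ref{thm:main}(ii) with $t=1-R/\beta$ to a test of risk at most $R$. Letting $R\downarrow R_n$, we obtain
\[
I_n(1+\eps,\beta)\le R_n\{12(1-R_n/\beta)^{-2}+2+\log(1/\eps)\}\quad\text{whenever}\ R_n<\beta .
\]
As $I_n(c,\beta)$ is nonincreasing in $c$, the first display gives (i), and the second gives (ii) and (iii). \qed

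\section{Proof of Theorem \ref{thm:level}}

A small proportional increase of the sample sizes raises the level to a power greater than one. The argument follows the read-$k$ tail bound of Gavinsky et al.\ (2015).

\begin{lemma}\label{lem:amp}
Let $\psi$ be a two-sample test with sample sizes $u,v$, size at most $a\in(0,1)$ and type II error at most $\beta$. Let $\gamma>1$. For any sample sizes $u'\ge\gamma u$ and $v'\ge\gamma v$, there is a test with size at most $2^\gamma a^{(1+\gamma)/2}$ and type II error at most $2\gamma\beta/(\gamma-1)$.
\end{lemma}

\begin{proof}
Let $T$ run over the $M$ pairs of subsamples of sizes $u,v$, and let $\bar\psi$ be the average of the values $\psi_T$. Reject when $\bar\psi\ge(1+\gamma)/(2\gamma)$. Markov's inequality for $1-\bar\psi$ bounds the type II error.

Each observation belongs to at most $M/\gamma$ of the pairs. By convexity, $\E_Pa^{-\psi_T}\le1+(a^{-1}-1)\E_P\psi_T\le2$. Lemma \ref{lem:facts}(b), with all weights equal to $\gamma/M$, gives $\E_Pa^{-\gamma\bar\psi}\le2^\gamma$. Markov's inequality now bounds the size.
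\end{proof}

(i) Fix $c'$ with $\max(c,1/2)<c'<1$, and put $\gamma=(c'/c)^{1/2}$. There is $k_0=k_0(c,c')$ such that $\lceil c'l\rceil\ge\gamma\lceil cl\rceil$ for $l\ge k_0$. Take tests of level $1/H$ whose type II errors tend to zero uniformly in $k$. Apply Lemma \ref{lem:amp} for $k\ge k_0$, and leave the other tests unchanged. The resulting $c'$-family has type II error $o(1)$ and integrated size at most $k_0/H+2^\gamma H^{(1-\gamma)/2}=o(1)$. Theorem \ref{thm:main}(i) gives $R_n\to0$.

(ii) By Lemma \ref{lem:facts}(c), there are almost invariant tests $\phi$ whose risk tends to zero. The tests $\psi_k$ constructed from $\phi$ in Theorem \ref{thm:main}(ii), with $t=1/2$ and $1+\eps\le c$, are then almost invariant. So $a_k=\E_P\psi_k$ does not depend on $P\in\cP$. We have $\kappa_n:=\sum_kw_ka_k\to0$, and the indices with $a_k>1/H$ have total weight at most $\kappa_nH$. For all other indices, $\beta_k(c)$ is at most the type II error of the family, which tends to zero. \qed

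\section{Proof of Theorem \ref{thm:gauss}}

All infima over tests in this proof are attained, by weak$^*$ compactness.

\textbf{Step 1}: For $q,t\in(0,1)$ and $a>0$, we claim that
\begin{align}\label{hyper}
B\big(\rho/q,\,t^{-2}a^{2/(1+q^2)}\big)\le B(\rho,a)+t .
\end{align}
Let $\psi$ attain $B(\rho,a)$. Put $T_q\psi(y)=\E\psi\{qy+(1-q^2)^{1/2}Z\}$ with $Z\sim N(0,\Sigma)$, and reject when $T_q\psi(Y)>t$. If $\theta\in(\rho/q)\Theta$, then $T_q\psi(Y)\in[0,1]$ has mean at least $1-B(\rho,a)$. So it exceeds $t$ with probability at least $1-B(\rho,a)-t$. If $\theta=0$, Lemma \ref{lem:facts}(d) bounds the rejection probability by $t^{-2}\|T_q\psi\|_2^2\le t^{-2}\|\psi\|_{1+q^2}^2\le t^{-2}a^{2/(1+q^2)}$.

\textbf{Step 2} (upper bound): We may assume $H>1$. Apply \eqref{hyper} at radius $(1-\eps)\rho$, with $q^2=1-\eps$, $a=1/H$ and $t=H^{-\eps/6}$. Since $2/(1+q^2)\ge1+\eps/2$, we obtain a test against $q\rho\Theta$ with level $H^{-1-\eps/6}$ and type II error at most $B\{(1-\eps)\rho,1/H\}+t$.

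With $u=\lceil(1-\eps)k\rceil$ and $v=\lceil(1-\eps)(n-k)\rceil$, apply this test to the difference of the sample means multiplied by $\{uv/(u+v)\}^{1/2}$. This vector has covariance $\Sigma$. Under $\cA_k$ its mean lies in $q\rho\Theta$, because $uv/(u+v)\ge q^2k(n-k)/n$. Theorem \ref{thm:main}(i) gives
\[
R_n(\rho)\le B\{(1-\eps)\rho,1/H\}+(1+2/\eps)H^{-\eps/6}.
\]

\textbf{Step 3} (lower bound): Let $C=14+\log(1/\eps)$ and $t=C^{1/3}H^{-\eps/18}$. We may assume $t<1$. By Theorem \ref{thm:main}(ii), for some $k$ the test $\psi_k$ has size at most $Ct^{-2}/H$ at $P=N(0,\Sigma)$. Its type II error is at most $\min\{1,R_n(\rho)/(1-t)\}\le R_n(\rho)+t$. Its sample sizes $u,v$ satisfy
\[
\omega^2:=uv/(u+v)\le(1+\eps)k(n-k)/n .
\]
Given $Y\sim N(\theta,\Sigma)$, draw independent $Z_1,\ldots,Z_{u+v}\sim N(0,\Sigma)$. Let $b_i=\omega/u$ for $i\le u$ and $b_i=-\omega/v$ for $i>u$, so that $\sum b_i^2=1$. The vectors
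\[
X_i=Z_i+b_i\Big(Y-\sum_jb_jZ_j\Big)
\]
are independent, with laws $N(b_i\theta,\Sigma)$. They form two samples with mean difference $\theta/\omega$, and the pair of laws lies in $\cA_k$ if $\theta\in(1+\eps)^{1/2}\rho\Theta$. Applying $\psi_k$ to them shows that
\[
B\{(1+\eps)^{1/2}\rho,\,Ct^{-2}/H\}\le R_n(\rho)+t .
\]
Now use \eqref{hyper} with $q^2=1/(1+\eps)$. The exponent $2/(1+q^2)$ lies in $[1+\eps/3,2]$, so the new level is at most $C^2t^{-6}H^{-1-\eps/3}=1/H$. Hence $B\{(1+\eps)\rho,1/H\}\le R_n(\rho)+2t$. \qed

\section{Proof of Theorem \ref{thm:rates}}

\subsection{Upper bounds}

In (i), $\cA_k$ is empty for $k<\rho^2/4$. We may therefore take $\lambda_n=\lceil\rho^2/4\rceil$, there being nothing to prove if this exceeds $K$. If $C_\eta\ge4$, then $\lambda_n\ge p/\sqrt n$, and so $H\le2e^L$. In (ii) the same bound holds with $\lambda_n=1$.

Put $a=\eta e^{-L}/10$, so that $\log(1/a)\lesssim L$ with a constant depending on $\eta$. For large $C_\eta$, Lemma \ref{lem:two} provides, for every nonempty $\cA_k$, a test with sample sizes $\lceil k/2\rceil,\lceil(n-k)/2\rceil$ and both errors at most $a$. Theorem \ref{thm:main}(i) with $\eps=1/2$ gives $R_n\le a+4Ha\le\eta$.

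\subsection{A general lower bound}

Call a finite measure \emph{admissible} if its mass is at least $1/2$ and its normalization belongs to $\cP$.

\begin{lemma}\label{lem:KL}
For $\eta\in(0,1)$ there are $M\ge1$ and $c_0>0$, depending only on $\eta$, with the following property. Let $\mu$ be a prior on admissible measures, and for each $k$ let $\Pi_k$ be a prior on pairs of them, all finitely supported. Suppose that the normalized pair lies in $\cA_k$ with $\Pi_k$-probability at least $1-\eta/8$. Given $(\tilde P,\tilde Q)$, draw two independent Poisson processes with intensities $Mk\tilde P$ and $Mn\tilde Q$. Let $\mathbb L_k$ be their law when $(\tilde P,\tilde Q)\sim\Pi_k$, and $\mathbb L_k^0$ their law when $\tilde P=\tilde Q\sim\mu$. If
\[
\max_k\KL(\mathbb L_k,\mathbb L_k^0)\le c_0\log(eH),
\]
then $R_n\ge1-\eta$.
\end{lemma}

\begin{proof}
Suppose that $\phi$ has risk below $1-\eta$. Apply Theorem \ref{thm:main}(ii) with $\eps=1/2$ and $t=\eta/2$. For some $k$, the test $\psi_k$ has $\mu$-average size at most $C/H$, where $C=C(\eta)$, and power at least $\eta/2$ on $\cA_k$.

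Put the points of each process in random order and apply $\psi_k$ to the initial ones, accepting if there are too few. At most $k$ and $2n$ points are needed. By Chebyshev's inequality, a shortage has probability at most $\eta/8$ if $M$ is large. The rejection probability is thus at most $C/H$ under $\mathbb L_k^0$ and at least $\eta/4$ under $\mathbb L_k$. By the data processing inequality,
\[
\KL(\mathbb L_k,\mathbb L_k^0)\ge(\eta/4)\log(H/C)-\log2 .
\]
If $c_0\le\eta/8$, this is a contradiction once $H\ge H_0(\eta)$.

If $H<H_0$, use $\phi$ in the same way with $k=K$. The two rejection probabilities differ by at least $3\eta/4$. Pinsker's inequality gives $\KL(\mathbb L_K,\mathbb L_K^0)\ge\eta^2$, a contradiction for small $c_0$.
\end{proof}

Increasing $\lambda_n$ shrinks $H_1$, so we may apply Lemma \ref{lem:KL} with any convenient $\lambda_n$. Below, hidden constants may depend on $\eta$, and in (ii) on $s,d,C_0$, but not on $c_\eta$.

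\subsection{Lower bound in (i)}

\textbf{Step 1}: Put $A=96/\eta$, $\lambda_n=\lceil4A^2\rho^2\rceil$ and $\xi=\xi_k=A\rho/\sqrt k\le1/2$. For small $c_\eta$ we have $\lambda_n\le\min(K,2r)$. Let $z=n^3/p^2$ and $m=\min(n,p)$. Then $1\le z\le n^3$, because $r\le n$, and
\[
r\le L+2p\sqrt{L/m}.
\]
Since $n\ge z^{1/6}$ and $n\sqrt m/p\ge\min(\sqrt n,\sqrt z)\ge z^{1/6}$, we get $n/r\ge z^{1/6}/(3L)$. Hence $H\ge\max[1,\log\{z^{1/6}/(18L)\}]\gtrsim e^L$, and so $\log(eH)\gtrsim L$. It suffices to construct priors with $\KL(\mathbb L_k,\mathbb L_k^0)\lesssim c_\eta L$.

\textbf{Step 2}: Let $p_0=p_0(\eta)$ be large. If $p\le p_0$ or $L\ge p\sqrt{L/m}$, then $r\lesssim L$. Use two categories, with $\tilde Q=(1/2,1/2)$ and $\tilde P=((1+\xi)/2,(1-\xi)/2)$, and let $\mu$ be the point mass at $\tilde Q$. This pair lies in $\cA_k$, and the divergence is at most $Mk\xi^2\lesssim c_\eta L$.

\textbf{Step 3}: Otherwise $p>p_0$ and $r\le3p\sqrt{L/m}$. We use heavy and light categories, as in Diakonikolas and Kane (2016) and Diakonikolas et al.\ (2021). Treat the categories independently. With probability $h=m/(2p)$, put $\tilde P_l=\tilde Q_l=1/m$. Otherwise put $\tilde Q_l=1/p$ and $\tilde P_l=(1\pm\xi)/p$, with a fair sign. Let $\mu$ be the law of $\tilde Q$, which does not depend on $k$.

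Both measures are admissible, and the mass of $\tilde P$ has mean at most $3/2$. If $p_0$ is large, then with probability at least $1-\eta/8$ each sign occurs at least $p/8$ times and the mass of $\tilde P$ is at most $24/\eta$. On this event, pairing categories of opposite signs shows that the normalized laws satisfy
\[
\|P-Q\|_1\ge\frac p8\cdot\frac{2\xi}p\cdot\frac\eta{24}=\frac\rho{\sqrt k}.
\]

\textbf{Step 4}: The pairs of counts are independent across categories under both laws. Let $q_x$ be the Poisson mass function with mean $x$. Put $x=Mk/p$, $y=Mn/p$ and $\bar q=(q_{x(1+\xi)}+q_{x(1-\xi)})/2$. Under $\mathbb L_k^0$ one pair has mass function
\[
\nu(i,j)=(1-h)q_x(i)q_y(j)+h\,q_{Mk/m}(i)q_{Mn/m}(j).
\]
Under $\mathbb L_k$ the factor $q_x$ is replaced by $\bar q$. The chi-squared divergence for one category is
\[
\chi^2=\sum_{i,j}\frac{(1-h)^2\{\bar q(i)-q_x(i)\}^2q_y(j)^2}{\nu(i,j)} .
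\]
Let $T_i=\{\bar q(i)-q_x(i)\}^2/q_x(i)$, so that $\sum_iT_i=\cosh(x\xi^2)-1$. Keeping only the first term of $\nu$ shows that the terms with a given $i$ sum to at most $T_i$. Hence $\log(1+\chi^2)\le x^2\xi^4/2$.

If $p>n$ we need a further factor $\zeta=n/p=2h$. In this case $x\le M\zeta$, $q_x(i)\le e^M\zeta^iq_{Mk/n}(i)$ and $q_y(j)\le e^Mq_M(j)$. Keeping only the second term of $\nu$ shows that the terms with $i\ge2$ sum to at most $2e^{2M}\zeta\sum_iT_i\lesssim\zeta x^2\xi^4$. For the remaining terms,
\[
T_0=e^{-x}\{\cosh(x\xi)-1\}^2,\qquad T_1=xe^{-x}\{\cosh(x\xi)-1-\xi\sinh(x\xi)\}^2,
\]
so $T_0+T_1\lesssim x^3\xi^4\lesssim\zeta x^2\xi^4$. In both cases,
\[
\KL(\mathbb L_k,\mathbb L_k^0)\le p\log(1+\chi^2)\lesssim mx^2\xi^4\lesssim m\rho^4/p^2\lesssim c_\eta^2L .
\]
Lemma \ref{lem:KL} completes the proof. \qed

\subsection{Lower bound in (ii)}

Take $\lambda_n=\min(\lceil\sqrt n\rceil,K)$. Then $\log(eH)\gtrsim L$, and $r_k\lesssim(\sqrt L/k)^{2s/(4s+d)}\lesssim1$ for $k\ge\lambda_n$. Let $\tilde Q$ be uniform, and let $\mu$ be the point mass at $\tilde Q$.

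Following Ingster (1987), fix a smooth $g\ne0$ with compact support in $(0,1)^d$ and integral zero. Let $\tilde P$ have density
\[
1+u^{-s}\sum_{j\in\{0,\ldots,u-1\}^d}\sigma_j\,g(ux-j),\qquad u=\big\lfloor\{\|g\|_1/(\rho r_k)\}^{1/s}\big\rfloor,
\]
where the $\sigma_j$ are independent fair signs. We scale $g$ so that these densities lie in $\cP$ for every integer $u\ge1$. For small $c_\eta$ we have $u\ge1$, and $\|\tilde P-\tilde Q\|_1=u^{-s}\|g\|_1\ge\rho r_k$. The Poisson data are independent over the $u^d$ cubes. On each cube the likelihood ratio has second moment $\cosh(Mku^{-2s-d}\|g\|_2^2)$. Hence
\[
\KL(\mathbb L_k,\mathbb L_k^0)\lesssim k^2u^{-4s-d}\lesssim\rho^{(4s+d)/s}L,
\]
and Lemma \ref{lem:KL} applies when $c_\eta$ is small. \qed

\section{Proof of Theorem \ref{thm:dep}}

Write $g=g_n$ and $\mathfrak b=\mathfrak b_n(g_n)$. By the definition of $\beta$-mixing and induction, the joint law of $l$ blocks separated by gaps of at least $g$ observations is within $l\mathfrak b$, in total variation, of the product of their laws.

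(i) Use the test of Section \ref{sec:grid} with $1-\eps\ge c$, keeping each stretch in time order. The two stretches in each application are separated by at least $\eps n-2\ge g$ observations for large $n$. The error bounds therefore increase by $O(H\mathfrak b/\eps)=o(1)$.

(ii) Let $\phi$ have size $\alpha\to0$ and type II error $\beta\to0$. Fix $\eps>0$ with $\eps<\min\{1/10,\delta/5,(c-1)/10\}$. By Assumption \ref{asmp:dep}(i), we can choose $\vartheta=\vartheta_n$ with
\[
\vartheta\lambda_n\to\infty,\qquad\vartheta g\to0,\qquad n\vartheta H\mathfrak b\to0 .
\]
Below, $n$ is large, and all $o(1)$ terms are uniform in $k,j,P,Q$.

\textbf{Step 1}: A \emph{cycle} of $P$ is a stretch of $P$ whose length is independent and geometric on $\{1,2,\ldots\}$ with mean $1/\vartheta$. Denote its law by $P^\circ$. A concatenation of independent cycles has law $P^\vartheta$.

Put $n^\circ=\lceil(1+\eps)\vartheta n\rceil$ and $m^\circ=\lceil2\eps\vartheta n\rceil$. Define a test $\phi^\circ$ on $n^\circ$ cycles by applying $\phi$ to the first $n$ observations of their concatenation, and by accepting if there are fewer than $n$. Then $\E_{P^\circ}\phi^\circ\le\alpha$ for $P\in\cP$. Let $\psi_j^\circ$, $j\le m^\circ$, be the tests that Lemma \ref{lem:key} constructs from $\phi^\circ$ with $t=1/2$.

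\textbf{Step 2}: Put $k'=\min\{k,\lfloor(1-4\eps)K\rfloor\}$. By Assumption \ref{asmp:dep}(iii), $k'\ge\lambda_n$ and $\cA_{k'}=\cA_k$. Let $J_k$ be the set of integers in $[(1+\eps)\vartheta k',(1+2\eps)\vartheta k']$, so that $|J_k|\ge\eps\vartheta k'/2$. We claim that, for $(P,Q)\in\cA_k$,
\begin{align}\label{avg}
\frac1{|J_k|}\sum_{j\in J_k}\E_{j,P^\circ,Q^\circ}(1-\phi^\circ)\le8\beta+o(1).
\end{align}
Extend the sequence of cycles indefinitely with cycles of $Q$, and let $T_j$ be the total length of the first $j$ cycles. By Chebyshev's inequality, for $j\in J_k$ the events $k'\le T_j\le(1+3\eps)k'$ and $T_{n^\circ}\ge n$ have probability $1-o(1)$. For each $1\le\tau<n$,
\[
\sum_{j\ge1}\E_{j,P^\circ,Q^\circ}\{(1-\phi)\ind{T_j=\tau}\}=\vartheta\,\E_{\tau,P^\vartheta,Q^\vartheta}(1-\phi),
\]
where $\phi$ is evaluated on the first $n$ observations and the segments on the right are independent. Indeed, a restart occurs after observation $\tau$ with probability $\vartheta$, independently of all other restarts, and the sum on the left decomposes this event by the number of earlier restarts.

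If $k'\le\tau\le(1+3\eps)k'$, then $\tau\le K$ and $(P^\vartheta,Q^\vartheta)\in\cA_\tau$, so the right side is at most $\vartheta\beta$. There are at most $4\eps k'$ such $\tau$. Summing over them and dividing by $|J_k|$ proves \eqref{avg}.

\textbf{Step 3}: To define $\psi_k$, draw $j$ uniformly from $J_k$. If $k\le\eps n$, then $k'=k$ and $j\le m^\circ$, and we use $\psi_j^\circ$. Otherwise we use $\phi^\circ$. Cut the first $j$ arguments of this test from the first stretch and the others from the second. The pieces have independent geometric lengths, and $g$ observations are discarded after each piece. Accept if either stretch is too short.

The length needed from the first stretch is at most $\{1+2\eps+o_p(1)\}k$. Since $k'\ge k-2\eps n-1$ and $n\le2(n-k)$, the length needed from the second is at most
\[
\{1+o_p(1)\}\{(1+3\eps)n-k'\}\le\{1+10\eps+o_p(1)\}(n-k).
\]
A shortage thus has probability $o(1)$, and it cannot increase the size. Given their lengths, the pieces are within $(n^\circ+m^\circ)\mathfrak b=o(1/H)$ of being independent. By Lemma \ref{lem:key} and \eqref{avg}, the type II error of $(\psi_k)$ is at most $2\alpha+16\beta+o(1)$.

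\textbf{Step 4}: The total variation errors contribute $o(1)$ to the integrated size. The indices $k>\eps n$ contribute at most $\alpha\{2+\log(1/\eps)\}$. For $k\le\eps n$, $j\in J_k$ implies $k\ge j/(2\vartheta)$. Hence these indices contribute at most
\[
\sum_{j=1}^{m^\circ}\E_{P^\circ}\psi_j^\circ\sum_{k\ge j/(2\vartheta)}\frac2{\eps\vartheta k^2}
\le\frac8\eps\sum_{j=1}^{m^\circ}\frac{\E_{P^\circ}\psi_j^\circ}j\le\frac{384\,\alpha}\eps,
\]
by Lemma \ref{lem:key}. The integrated size therefore tends to zero. \qed

\section{Some useful facts}\label{sec:facts}

\begin{lemma}\label{lem:facts}
(a) Let $\Psi$ be a compact convex set and $\mathcal M$ a convex set. If $F:\Psi\times\mathcal M\to\mathbb R$ is affine in each argument and continuous in the first, then $\min_\Psi\sup_{\mathcal M}F=\sup_{\mathcal M}\min_\Psi F$.

(b) Let $Z_1,\ldots,Z_N$ be independent, and let $F_T\ge0$ depend only on $(Z_i)_{i\in T}$. If the weights $\gamma_T>0$ satisfy $\sum_{T\ni i}\gamma_T\le1$ for every $i$, then $\E\prod_TF_T^{\gamma_T}\le\prod_T(\E F_T)^{\gamma_T}$.

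(c) Suppose that a dominated testing problem on a Euclidean space is invariant under a closed solvable group of affine maps. For every test there is an almost invariant test whose size and type II error are no larger.

(d) With $T_q$ as in the proof of Theorem \ref{thm:gauss} and norms taken under $N(0,\Sigma)$, $\|T_q\psi\|_2\le\|\psi\|_{1+q^2}$.
\end{lemma}
\begin{proof}
For (a), (b) and (d), see Fan (1953), Finner (1992) and Nelson (1973), respectively. Part (c) is the Hunt--Stein theorem (Lehmann and Romano, 2005, Theorem 8.5.1). It applies because solvable groups are amenable (Bondar and Milnes, 1981).
\end{proof}

\begin{lemma}\label{lem:two}
Let $0<a<1/2$ and $0<\Delta\le2$. Samples of sizes $u\le v$ suffice to test $P=Q$ against $\|P-Q\|_1\ge\Delta$, with both errors at most $a$, in each of the following cases.

(a) The laws are on $p$ categories, and, for an absolute constant $C$,
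\[
u\Delta^2\ge C\big[p\{\log(1/a)/\min(p,v)\}^{1/2}+\log(1/a)\big].
\]

(b) The laws are as in Theorem \ref{thm:rates}(ii), and, for a constant $C=C(s,d,C_0)$,
\[
u\ge C\big[\{\log(1/a)\}^{1/2}\Delta^{-(4s+d)/(2s)}+\log(1/a)\Delta^{-2}\big].
\]
\end{lemma}
\begin{proof}
See Theorem 1.5 in the arXiv version of Diakonikolas et al.\ (2021) for (a), and Table 1 of Gerber et al.\ (2023) for (b).
\end{proof}

\section*{References}
{\small\parindent0pt\parskip3pt

Arias-Castro, E., Cand\`es, E. J. and Durand, A. (2011). Detection of an anomalous cluster in a network. \emph{Ann. Statist.} 39, 278--304.

Baraud, Y. (2002). Non-asymptotic minimax rates of testing in signal detection. \emph{Bernoulli} 8, 577--606.

Bombieri, E. (1971). A note on the large sieve. \emph{Acta Arith.} 18, 401--404.

Bondar, J. V. and Milnes, P. (1981). Amenability: a survey for statistical applications of Hunt--Stein and related conditions on groups. \emph{Z. Wahrsch. Verw. Gebiete} 57, 103--128.

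Darling, D. A. and Erd\H{o}s, P. (1956). A limit theorem for the maximum of normalized sums of independent random variables. \emph{Duke Math. J.} 23, 143--155.

Dembo, A., Kagan, A. and Shepp, L. A. (2001). Remarks on the maximum correlation coefficient. \emph{Bernoulli} 7, 343--350.

Diakonikolas, I., Gouleakis, T., Kane, D. M., Peebles, J. and Price, E. (2021). Optimal testing of discrete distributions with high probability. \emph{Proc. STOC}, 542--555. arXiv:2009.06540.

Diakonikolas, I. and Kane, D. M. (2016). A new approach for testing properties of discrete distributions. \emph{Proc. FOCS}. arXiv:1601.05557.

Enikeeva, F. and Harchaoui, Z. (2019). High-dimensional change-point detection under sparse alternatives. \emph{Ann. Statist.} 47, 2051--2079.

Erd\H{o}s, P. (1942). On the law of the iterated logarithm. \emph{Ann. of Math.} 43, 419--436.

Fan, K. (1953). Minimax theorems. \emph{Proc. Natl. Acad. Sci. USA} 39, 42--47.

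Finner, H. (1992). A generalization of H\"older's inequality and some probability inequalities. \emph{Ann. Probab.} 20, 1893--1901.

Gavinsky, D., Lovett, S., Saks, M. and Srinivasan, S. (2015). A tail bound for read-$k$ families of functions. \emph{Random Structures Algorithms} 47, 99--108.

Gerber, P. R., Han, Y. and Polyanskiy, Y. (2023). Minimax optimal testing by classification. \emph{Proc. COLT}. arXiv:2306.11085.

Ingster, Yu. I. (1987). Minimax testing of nonparametric hypotheses on a distribution density in the $L_p$ metrics. \emph{Theory Probab. Appl.} 31, 333--337.

Jirak, M. (2015). Uniform change point tests in high dimension. \emph{Ann. Statist.} 43, 2451--2483.

Lehmann, E. L. and Romano, J. P. (2005). \emph{Testing Statistical Hypotheses}, 3rd ed. Springer.

Li, M., Chen, Y., Wang, T. and Yu, Y. (2023). Robust mean change point testing in high-dimensional data with heavy tails. arXiv:2305.18987.

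Liu, H., Gao, C. and Samworth, R. J. (2021). Minimax rates in sparse, high-dimensional change point detection. \emph{Ann. Statist.} 49, 1081--1112.

Madrid Padilla, O. H., Yu, Y., Wang, D. and Rinaldo, A. (2019). Optimal nonparametric multivariate change point detection and localization. arXiv:1910.13289.

Moen, P. A. J. (2024). Minimax rates in variance and covariance changepoint testing. arXiv:2405.07757.

Nelson, E. (1973). The free Markoff field. \emph{J. Funct. Anal.} 12, 211--227.

Pilliat, E., Carpentier, A. and Verzelen, N. (2023). Optimal multiple change-point detection for high-dimensional data. \emph{Electron. J. Stat.} 17, 1240--1315.

Ramdas, A. (2026). A complete characterization of sequential testability and change detectability in i.i.d.\ models. arXiv:2609.05752.

Stanley, R. P. (1988). Differential posets. \emph{J. Amer. Math. Soc.} 1, 919--961.

Verzelen, N., Fromont, M., Lerasle, M. and Reynaud-Bouret, P. (2023). Optimal change-point detection and localization. \emph{Ann. Statist.} 51, 1586--1610.

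Wang, G. and Feng, L. (2022). Computationally efficient and data-adaptive changepoint inference in high dimension. arXiv:2205.00709.

Wang, G., Zou, C. and Yin, G. (2018). Change-point detection in multinomial data with a large number of categories. \emph{Ann. Statist.} 46, 2020--2044.

Yan, G., Zhuang, D. and Feng, L. (2026). Analytically calibrated upper L-statistics for high-dimensional mean change-point testing. arXiv:2611.04364.

Zhao, P. and Feng, L. (2026). Nonparametric change-point detection and inference for high-dimensional distributions. arXiv:2609.14380.
\par}
\end{document}
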